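\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand\ex{\ensuremath{\mathrm{ex}}}
\newcommand\cA{{\mathcal A}}
\newcommand\cH{{\mathcal H}}

\title{On Tur\'an problems for expansions and\\ Ramsey numbers of bounded degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $F$ be a graph with $m$ vertices and maximum degree at most $\Delta$. We prove that for every $r\ge\Delta$, an $n$-vertex $F$-free graph contains $O_r(n^{\Delta}m^{r-\Delta})$ copies of $K_r$. This is sharp in both $n$ and $m$. It follows that the $r$-uniform expansion of $F$ has Tur\'an number $O(n^{r-1})$ for every $r\ge \Delta+1$, and this range is best possible. For $r\ge\Delta+2$ we determine this Tur\'an number asymptotically. The clique bound also shows that the Ramsey number of $F$ is at most $2^{8\Delta+6}m$, which matches the lower bound of Graham, R\"odl and Ruci\'nski up to the constant in the exponent. Finally, for any fixed number of colors, every graph with $e$ edges and no isolated vertices has Ramsey number $2^{O(\sqrt e)}$.
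\end{abstract}

\section{Introduction}

One of the basic results on sparse forbidden graphs is a theorem of F\"uredi \cite{fur} and of Alon, Krivelevich and Sudakov \cite{aks}: if $F$ is bipartite and all degrees on one side are at most $\Delta$, then an $n$-vertex $F$-free graph has $O(n^{2-1/\Delta})$ edges. When $F$ is not bipartite, a degree bound cannot force the number of edges to be subquadratic, and it is natural to count cliques instead. Following Alon and Shikhelman \cite{as}, we write $\ex(n,K_r,F)$ for the maximum number of copies of $K_r$ in an $F$-free graph on $n$ vertices.

This function is closely tied to a hypergraph problem. The \textit{expansion} $F^{(r)+}$ is the $r$-uniform hypergraph ($r$-graph) that arises from $F$ when every edge receives $r-2$ private new vertices. Let $\ex_r(n,F^{(r)+})$ be the maximum number of hyperedges in an $n$-vertex $r$-graph without a copy of $F^{(r)+}$. Gerbner \cite{ger} proved that
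\begin{equation}\label{gerbner}
\ex_r(n,F^{(r)+})=\ex(n,K_r,F)+O(n^{r-1}).
\end{equation}
The term $n^{r-1}$ comes from the following construction. A \textit{crosscut} of a hypergraph is a vertex set that meets every hyperedge in exactly one vertex. For $r\ge 3$, let $\sigma=\sigma(F^{(r)+})$ be the order of a smallest crosscut of $F^{(r)+}$. The $r$-sets that meet a fixed set of $\sigma-1$ vertices exactly once show that
\begin{equation}\label{cross}
\ex_r(n,F^{(r)+})\ge(\sigma-1)\binom{n-\sigma+1}{r-1}.
\end{equation}
Two central problems in the survey of Mubayi and Verstra\"ete \cite{mv} are to decide when (\ref{cross}) has the right order of magnitude (they focus on $r=3$), and when it is asymptotically sharp. By (\ref{gerbner}), the first one asks when $\ex(n,K_r,F)=O(n^{r-1})$.

The bound (\ref{cross}) is asymptotically sharp for forests \cite{fur2,kmv2} and for cycles \cite{fj,kmv1}. Kostochka, Mubayi and Verstra\"ete \cite{kmv3} proved $\ex_3(n,F^{(3)+})=O(n^2)$ for graphs of treewidth at most two and for sufficiently sparse bipartite graphs, while Goenka \cite{goe} showed that this bound fails already for $K_{1,2,2}$. The results we know of for general graphs need a large uniformity. Keller and Lifshitz \cite{kl} take $r$ large in terms of the number of edges of $F$, and Keevash, Lifshitz, Long and Minzer \cite{kllm} take $r$ large in terms of its maximum degree. (Both papers also treat much smaller $n$ than we do.) A theorem of Fox, Sankar, Simkin, Tidor and Zhou \cite{fsstz}, together with the Kruskal--Katona theorem, gives $\ex(n,K_r,F)=O(n^{r-1})$ once $r$ exceeds a superexponential function of the maximum degree.

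Our main result is a sharp bound on the number of cliques in terms of the maximum degree.

\begin{thm}\label{main}
Let $r\ge\Delta\ge 1$ and let $F$ be a graph with $m$ vertices and maximum degree at most $\Delta$. Then for every $n$,
\[
\ex(n,K_r,F)\le \frac{2^r}{r!}\binom{r+\Delta}{\Delta}(\Delta n)^{\Delta}m^{r-\Delta}.
\]
\end{thm}

Thus the exponent of $n$ stops growing when $r$ reaches $\Delta$. To see that the bound is sharp, let $F$ consist of $s>r-\Delta$ disjoint copies of $K_{\Delta+1}$, and let $n\ge m=s(\Delta+1)$. Join a clique of order $s-1$ to a balanced complete $\Delta$-partite graph on $n-s+1$ vertices. The resulting graph is $F$-free and has at least $\binom{s-1}{r-\Delta}\lfloor (n-s+1)/\Delta\rfloor^{\Delta}=\Omega_r(n^\Delta m^{r-\Delta})$ copies of $K_r$.

Our argument also allows an independent set of vertices of larger degree. We say that $F$ is \textit{$\Delta$-separated} if no two vertices of degree more than $\Delta$ are adjacent.

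\begin{thm}\label{main2}
Let $r\ge\Delta\ge 1$ and $D\ge\Delta$. If $F$ is a $\Delta$-separated graph with $m$ vertices and maximum degree at most $D$, then for every $n$,
\[
\ex(n,K_r,F)\le \frac{2^r}{r!}\binom{r+\Delta}{\Delta}(D n)^{\Delta}m^{r-\Delta}.
\]
\end{thm}

For expansions we obtain the following.

\begin{thm}\label{expa}
Let $\Delta\ge 1$, $r\ge 3$, and let $F$ be a $\Delta$-separated graph with at least one edge.

\textbf{(i)} If $r\ge \Delta+1$, then $\ex_r(n,F^{(r)+})=O(n^{r-1})$.

\textbf{(ii)} If $r\ge\Delta+3$, or if $r=\Delta+2$ and $F$ has maximum degree at most $\Delta$, then
\[
\ex_r(n,F^{(r)+})=\bigl(\sigma(F^{(r)+})-1+o(1)\bigr)\binom{n}{r-1}.
\]
\end{thm}

The range in \textbf{(i)} cannot be extended: for $r=\Delta$ and $F=K_{\Delta+1}$, the complete balanced $r$-partite $r$-graph is $F^{(r)+}$-free. The case $r=3$, $\Delta=2$ gives a quadratic bound for every graph that is obtained from an arbitrary graph by subdividing each edge at least once.

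Since Theorem \ref{main} holds for all $n$ and $m$, it applies even when $m$ is linear in $n$. This leads to Ramsey theory. Let $R_q(F)$ be the least $n$ such that every $q$-coloring of the edges of $K_n$ contains a monochromatic copy of $F$. Confirming a conjecture of Burr and Erd\H os, Chv\'atal, R\"odl, Szemer\'edi and Trotter \cite{crst} proved that $R_2(F)\le c(\Delta)m$ for every $m$-vertex graph $F$ of maximum degree $\Delta$. Graham, R\"odl and Ruci\'nski \cite{grr} showed that the best such constant satisfies $2^{\Omega(\Delta)}\le c(\Delta)\le 2^{O(\Delta\log^2\Delta)}$, and Conlon, Fox and Sudakov \cite{cfs} improved the upper bound to $2^{O(\Delta\log\Delta)}$. Whether $c(\Delta)=2^{O(\Delta)}$ is a well-known problem, see \cite{cfs,cfs2}. For bipartite graphs it was solved by Conlon \cite{con} and by Fox and Sudakov \cite{fs}. For $q\ge 3$ colors, the best bound that we are aware of is $2^{O_q(\Delta^2)}m$, from \cite{fs}.

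A related theorem of Sudakov \cite{sud}, conjectured by Erd\H os, states that $R_2(F)=2^{O(\sqrt e)}$ if $F$ has $e$ edges and no isolated vertices. Its extension to more colors is another problem discussed in \cite{cfs2}. There the best bound that we are aware of is $2^{O_q(e^{2/3})}$, see \cite{jp}. We settle both problems.

\begin{thm}\label{ramsey} Let $q\ge 2$.

\textbf{(i)} If $F$ has $m$ vertices and maximum degree at most $\Delta\ge1$, then
\[
R_q(F)\le 28q\,R_q(K_{2\Delta})^2\,m\le 28q^{4q\Delta+1}m.
\]
In particular, $R_2(F)\le 2^{8\Delta+6}m$.

\textbf{(ii)} If $F$ has $e\ge 1$ edges and no isolated vertices, then $R_q(F)\le q^{O(q\sqrt e)}$.
\end{thm}

For fixed $q$, both bounds are best possible up to the constant in the exponent, by \cite{grr} and by the exponential lower bound for cliques, respectively.

Let us describe the proof of Theorem \ref{main} and its origins. We fix a clique $t_1,\dots,t_r$ and embed $F$ into the nested common neighborhoods of its initial segments, starting from the smallest. Nested neighborhoods were used in this way by Fox and Sudakov \cite{fs}, and we choose the images of the vertices by a greedy rule of the type used in \cite{con,fs}. In the known argument each color class of $F$ is assigned to one of the neighborhoods in advance, and about $\Delta$ random vertices are spent on each class. This is the source of the exponent $\Delta^2$. The new idea is to assign nothing in advance. A vertex of $F$ waits until its set of candidates is large, and vertices with more candidates go first. If a vertex is never embedded, then the images of its at most $\Delta$ neighbors almost determine the clique, and this can happen for only few cliques.

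\section{The structure of cliques in $F$-free graphs}

Throughout this section $r,\Delta,D,m$ and $F$ are as in Theorem \ref{main2}, and $G$ is a graph on $n$ vertices. For $S\subseteq V(G)$ we let $N(S)$ be the set of vertices adjacent to every vertex of $S$, with $N(\emptyset)=V(G)$. An \textit{ordered clique} is a sequence $T=(t_1,\dots,t_r)$ of pairwise adjacent vertices of $G$. We refer to the numbers $1,\dots,r$ as \textit{levels}.

A \textit{history} is a sequence
\[
h=\bigl((x_1,\ell_1),\dots,(x_j,\ell_j)\bigr),\qquad 0\le j\le\Delta,\quad x_a\in V(G),\quad r\ge \ell_1\ge\dots\ge\ell_j\ge 1.
\]
Its length $j$ is denoted by $|h|$, and the empty history by $\emptyset$. Later a history will record where and when the neighbors of a vertex of $F$ were embedded. A level is \textit{occupied} in $h$ if it is one of $\ell_1,\dots,\ell_j$, and it is \textit{free} otherwise. For an ordered clique $T$ and a level $\ell$, put
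\[
C_\ell(T,h)=N\bigl(\{t_i: i<\ell\}\cup\{x_a:\ell_a>\ell\}\bigr).
\]
This set depends on $T$ only through $t_1,\dots,t_{\ell-1}$. We say that $h$ is \textit{bad} for $T$ if
\begin{itemize}
\item $t_\ell\in C_\ell(T,h)$ for every level $\ell$, and
\item $|C_\ell(T,h)|<2m$ for every free level $\ell$.
\end{itemize}
Define the \textit{weight} and the \textit{danger} of $h$ by
\[
w_T(h)=\Bigl(\frac Dm\Bigr)^{|h|}\prod_{\ell\text{ occupied in }h}\frac{2m}{\max\{2m,|C_\ell(T,h)|\}},
\qquad
\Phi_T(h)=\frac{1}{w_T(h)}\sum_{h'}w_T(h'),
\]
where the sum runs over the histories $h'$ that are bad for $T$ and have $h$ as an initial segment, including $h'=h$ if $h$ is bad. In particular, a bad history has danger at least $1$.

We first show that the total danger of the empty history is small.

\begin{prop}\label{count}
If $Dn\ge m$, then
\[
\sum_T\Phi_T(\emptyset)\le 2^r\binom{r+\Delta}{\Delta}(Dn)^\Delta m^{r-\Delta},
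\]
where $T$ runs over the ordered cliques of $G$.
\end{prop}

\begin{proof}
Fix a history $h$. For any vertices $t_1,\dots,t_\ell$ of $G$, let $C_\ell=N(\{t_i: i<\ell\}\cup\{x_a:\ell_a>\ell\})$ and
\[
g_\ell(t_1,\dots,t_\ell)=
\begin{cases}
2m/\max\{2m,|C_\ell|\} &\text{if $t_\ell\in C_\ell$ and $\ell$ is occupied,}\\
1 &\text{if $t_\ell\in C_\ell$, $\ell$ is free and $|C_\ell|<2m$,}\\
0 &\text{otherwise.}
\end{cases}
\]
As $C_\ell$ does not depend on $t_\ell$, we have $\sum_{t_\ell}g_\ell(t_1,\dots,t_\ell)\le 2m$ for all $t_1,\dots,t_{\ell-1}$, whether $\ell$ is occupied or free. If $h$ is bad for $T$, then $w_T(h)=(D/m)^{|h|}\prod_{\ell=1}^r g_\ell(t_1,\dots,t_\ell)$. Summing over $t_r$, then over $t_{r-1}$, and so on, we obtain
\[
\sum_{T:\ h\text{ is bad for }T}w_T(h)\le \Bigl(\frac Dm\Bigr)^{|h|}(2m)^r .
\]
There are $\binom{r+j-1}{j}n^j$ histories of length $j$, and $w_T(\emptyset)=1$. Therefore
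\[
\sum_T\Phi_T(\emptyset)\le (2m)^r\sum_{j=0}^{\Delta}\binom{r+j-1}{j}\Bigl(\frac{Dn}{m}\Bigr)^j\le (2m)^r\binom{r+\Delta}{\Delta}\Bigl(\frac{Dn}{m}\Bigr)^\Delta. \qedhere
\]
\end{proof}

Next we examine how the danger changes when a history is extended. Suppose that $|h|<\Delta$ and that no level smaller than $\ell$ is occupied in $h$. We write $h+(x,\ell)$ for the history obtained by appending $(x,\ell)$ to $h$, and we let
\[
p_T(h,\ell)=
\begin{cases}
2m &\text{if $\ell$ is occupied in $h$,}\\
\max\{2m,|C_\ell(T,h)|\} &\text{if $\ell$ is free in $h$.}
\end{cases}
\]

\begin{lemma}\label{step}
Let $h$ and $\ell$ be as above. If $\Phi_T(h)<1$, then fewer than $p_T(h,\ell)/(2D)$ vertices $x$ satisfy $\Phi_T(h+(x,\ell))\ge 1$.
\end{lemma}

\begin{proof}
Appending $(x,\ell)$ does not change the sets $C_{\ell'}(T,h)$ with $\ell'\ge\ell$. Hence for every $x$,
\[
w_T(h+(x,\ell))=\frac{2D}{p_T(h,\ell)}\,w_T(h).
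\]
A history extends $h+(x,\ell)$ for at most one $x$, and in that case it also extends $h$. It follows that
\[
\frac{2D}{p_T(h,\ell)}\sum_{x\in V(G)}\Phi_T(h+(x,\ell))\le \Phi_T(h)<1,
\]
which implies the statement.
\end{proof}

The following proposition contains the embedding procedure.

\begin{prop}\label{embed}
If $G$ is $F$-free, then $\Phi_T(\emptyset)\ge 1$ for every ordered clique $T$ of $G$.
\end{prop}

\begin{proof}
We assume that $\Phi_T(\emptyset)<1$ and construct a copy of $F$. Call a vertex of $F$ \textit{small} if its degree is at most $\Delta$, and \textit{large} otherwise. The large vertices form an independent set.

We build an injection $\varphi:V(F)\to V(G)$ in $r$ rounds, which are indexed by the levels $\ell=r,r-1,\dots,1$ in this order. A vertex of $F$ is \textit{waiting} as long as its image has not been chosen. Every small waiting vertex $v$ has a history $h(v)$. It is empty at the start, and whenever a neighbor $u$ of $v$ is embedded in round $\ell$, we append $(\varphi(u),\ell)$ to it. We will maintain that
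\begin{equation}\label{inv}
\Phi_T(h(v))<1\quad\text{for every small waiting vertex $v$.}
\end{equation}
This holds at the start by our assumption.

At the beginning of round $\ell$, each waiting vertex $v$ receives the set of \textit{candidates}
\[
C_\ell(v)=N\bigl(\{t_i:i<\ell\}\cup\{\varphi(u): uv\in E(F),\ u\text{ was embedded in a round }\ell'>\ell\}\bigr).
\]
This set is not updated during the round. If $v$ is small, then $C_\ell(v)=C_\ell(T,h(v))$, and this stays true when $h(v)$ is extended in this round or in a later one. We list the waiting vertices in non-increasing order of $|C_\ell(v)|$, breaking ties in favor of large vertices, and go through the list. When we reach a vertex $u$, we embed it if
\[
|C_\ell(u)|\ge 2m\quad\text{and no neighbor of $u$ has been embedded in this round,}
\]
and otherwise we skip it. In the first case $\varphi(u)$ will be an unused vertex of $C_\ell(u)$.

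Let us show that $\varphi(u)$ can be chosen so that (\ref{inv}) is preserved. Consider a small waiting neighbor $v$ of $u$. We have $|h(v)|<\Delta$, since $u$ has not been embedded yet. We claim that
\begin{equation}\label{price}
p_T(h(v),\ell)\le |C_\ell(u)|.
\end{equation}
If $\ell$ is occupied in $h(v)$, then the left side is $2m$ and the claim holds. Assume that $\ell$ is free, that is, no neighbor of $v$ has been embedded in this round so far. If $v$ preceded $u$ on the list, then we would have $|C_\ell(v)|\ge|C_\ell(u)|\ge 2m$, and $v$ would have been embedded. So $v$ comes after $u$. Hence $|C_\ell(v)|\le|C_\ell(u)|$, which proves (\ref{price}).

By (\ref{inv}), (\ref{price}) and Lemma \ref{step}, fewer than $|C_\ell(u)|/(2D)$ choices of $\varphi(u)$ would violate (\ref{inv}) at $v$. As $u$ has at most $D$ neighbors, at most $|C_\ell(u)|/2$ vertices are excluded in this way. Fewer than $m\le|C_\ell(u)|/2$ vertices have been used already, so a suitable $\varphi(u)\in C_\ell(u)$ exists.

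It remains to show that every vertex gets embedded. The empty history is not bad, because $\Phi_T(\emptyset)<1$. Since $t_\ell\in C_\ell(T,\emptyset)$ for all $\ell$, some level satisfies $|C_\ell(T,\emptyset)|\ge 2m$. Let $\ell$ be the largest such level. Nothing is embedded before round $\ell$, and so in round $\ell$ all vertices have the same set of candidates $C_\ell(T,\emptyset)$. The large vertices are at the front of the list and are pairwise non-adjacent. Thus all of them are embedded in this round.

Suppose that a small vertex $v$ is still waiting after the last round, and let $h$ be its final history. A vertex embedded in round $\ell'$ has its image in $N(\{t_i:i<\ell'\})$, so this image is adjacent to $t_\ell$ for every $\ell<\ell'$. As $T$ is a clique, it follows that $t_\ell\in C_\ell(T,h)$ for every $\ell$. If $\ell$ is free in $h$, then $v$ was skipped in round $\ell$ although none of its neighbors was embedded in that round. Hence $|C_\ell(T,h)|<2m$. This means that $h$ is bad, so $\Phi_T(h)\ge 1$, contradicting (\ref{inv}).

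Thus $\varphi$ is an injection defined on all of $V(F)$. Adjacent vertices of $F$ are embedded in different rounds, and every candidate of the later one is adjacent to the image of the earlier one. So $\varphi$ gives a copy of $F$ in $G$, a contradiction.
\end{proof}

\section{Proofs}

We start with Theorem \ref{main2}. Theorem \ref{main} is its special case $D=\Delta$.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $G$ be an $n$-vertex $F$-free graph. It has $r!$ ordered cliques for each copy of $K_r$, so we need to show that there are at most $2^r\binom{r+\Delta}{\Delta}(Dn)^\Delta m^{r-\Delta}$ ordered cliques. If $m>n$, then this bound is larger than $n^r$ and there is nothing to prove. Otherwise Proposition \ref{embed} shows that the number of ordered cliques is at most $\sum_T\Phi_T(\emptyset)$, and we apply Proposition \ref{count}.
\end{proof}

We turn to expansions. Two classical results will be needed. The first is a theorem of Erd\H os \cite{erd}: for fixed $k$, $b$ and $c>0$, if $n$ is large enough, then every $n$-vertex $k$-graph with at least $cn^k$ hyperedges contains a complete $k$-partite $k$-graph with parts of order $b$. The second is the partite form of the canonical Ramsey theorem.

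\begin{lemma}[Erd\H os and Rado \cite{er}]\label{canon}
For all $k$ and $b$ there is a $b'$ with the following property. If $z$ is any function on $V_1\times\dots\times V_k$, where $|V_j|\ge b'$ for each $j$, then there are sets $W_j\subseteq V_j$ of order $b$ and a set $J\subseteq\{1,\dots,k\}$ such that for $A,A'\in W_1\times\dots\times W_k$ we have $z(A)=z(A')$ if and only if $A$ and $A'$ agree in all the coordinates in $J$.
\end{lemma}

To derive this from the usual form, enumerate each $V_j$, give the $k$-set $i_1<\dots<i_k$ the value of $z$ at the tuple whose $j$th coordinate is the $i_j$th element of $V_j$, and split a canonical set of order $kb$ into $k$ consecutive blocks.

The passage from Theorem \ref{main2} to the asymptotics follows the method of Kostochka, Mubayi and Verstra\"ete \cite{kmv1,kmv2}, which combines random sampling with Lemma \ref{canon}.

\begin{proof}[Proof of Theorem \ref{expa}]
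Theorem \ref{main2} gives $\ex(n,K_r,F)=O(n^\Delta)$, so \textbf{(i)} follows from (\ref{gerbner}). The lower bound in \textbf{(ii)} is (\ref{cross}), and we only need to prove the upper bound. Let $\sigma=\sigma(F^{(r)+})$ and $b=|V(F^{(r)+})|$.

First we show that $F$ has a proper coloring with colors $1,\dots,r-1$ in which at most $\sigma$ edges have an endpoint of color $1$. We have $\chi(F)\le\Delta+1$, since we can give one color to all vertices of degree more than $\Delta$ and color the others greedily. So for $r\ge\Delta+3$ we can avoid color $1$ altogether. Assume that $r=\Delta+2$ and that $F$ has maximum degree at most $\Delta$. By Brooks' theorem, a component can be colored with $2,\dots,r-1$ unless it is $K_{\Delta+1}$, or $\Delta=2$ and it is an odd cycle. In each such exceptional component we give color $1$ to exactly one vertex, which has degree $\Delta$, and color the rest with $2,\dots,r-1$. A crosscut of the expansion of $K_{\Delta+1}$ contains at most one vertex of the clique, so it has order at least $1+\binom{\Delta}{2}\ge\Delta$. A crosscut of the expansion of an odd cycle has order at least $2$. Hence each exceptional component contributes at least $\Delta$ to $\sigma$, and the coloring is as required. We fix this coloring.

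Let $\varepsilon>0$ and let $n$ be large. Suppose that $\cH$ is an $n$-vertex $F^{(r)+}$-free $r$-graph with at least $(\sigma-1+\varepsilon)\binom{n}{r-1}$ hyperedges. As long as some $(r-1)$-set lies in at least one and at most $b$ of the remaining hyperedges, we delete all these hyperedges. Let $\cH_0$ be the $r$-graph at the end, and let $G_0$ be the graph of the pairs covered by its hyperedges.

We claim that $G_0$ is $F$-free. Let $uv\in E(G_0)$ and let $W$ be a set of at most $b$ vertices. Take a hyperedge of $\cH_0$ containing $u$ and $v$. Each $(r-1)$-subset of a hyperedge of $\cH_0$ has more than $b$ extensions in $\cH_0$. So we can replace the vertices of our hyperedge that lie in $W\setminus\{u,v\}$ by vertices outside $W$, one at a time. Thus some hyperedge contains $u$ and $v$ and no other vertex of $W$. Applying this to one edge after the other, we could extend any copy of $F$ in $G_0$ to a copy of $F^{(r)+}$ in $\cH$. This proves the claim. The hyperedges of $\cH_0$ are cliques of $G_0$, so Theorem \ref{main2} yields $|E(\cH_0)|=O(n^\Delta)=O(n^{r-2})$.

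Let $\cA$ be the family of $(r-1)$-sets that lie in at least $\sigma$ hyperedges of $\cH$. Each $(r-1)$-set is used in at most one deletion step, so at most $(\sigma-1)\binom n{r-1}+b|\cA|$ hyperedges were deleted. It follows that $|\cA|\ge\frac{\varepsilon}{2b}\binom n{r-1}$. For each $A\in\cA$ we choose distinct vertices $z_1(A),\dots,z_\sigma(A)$ such that every $A\cup\{z_i(A)\}$ is a hyperedge of $\cH$. Place the vertices of $\cH$ into sets $Y_0,Y_1,\dots,Y_\sigma$ independently and uniformly at random, and keep $A$ if $A\subseteq Y_0$ and $z_i(A)\in Y_i$ for $1\le i\le\sigma$. For some outcome we keep at least $(\sigma+1)^{-(r-1+\sigma)}|\cA|=\Omega(n^{r-1})$ sets.

Now we apply the theorem of Erd\H os to the sets that were kept, and then Lemma \ref{canon} to $z_1,\dots,z_\sigma$ in turn. We obtain disjoint sets $W_1,\dots,W_{r-1}\subseteq Y_0$ of order $b$, all of whose transversals were kept, and sets $J_1,\dots,J_\sigma\subseteq\{1,\dots,r-1\}$ such that for any two transversals $A$ and $A'$,
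\[
z_i(A)=z_i(A')\quad\text{if and only if}\quad A\cap W_j=A'\cap W_j\ \text{ for all } j\in J_i.
\]

Assume first that every $J_i$ is empty. Then $z_1,\dots,z_\sigma$ take distinct constant values on the transversals. We map a smallest crosscut $X$ of $F^{(r)+}$ to these $\sigma$ vertices. Our coloring of $F$, restricted to $V(F)\setminus X$, extends to a coloring of $V(F^{(r)+})\setminus X$ in which every hyperedge has each of the $r-1$ colors exactly once. Mapping the vertices of color $j$ injectively into $W_j$, we obtain a copy of $F^{(r)+}$ in $\cH$, a contradiction.

Otherwise we may assume by symmetry that $1\in J_1$. We extend our coloring of $F$ to $F^{(r-1)+}$ so that every hyperedge has all the $r-1$ colors, and we map the vertices of color $j$ injectively into $W_j$. (Here $F^{(2)+}=F$.) In this way each edge $f$ of $F$ corresponds to a transversal $A_f$. We assign distinct indices $i(f)\in\{1,\dots,\sigma\}$ to the edges that have an endpoint of color $1$, and we set $i(f)=1$ for all other edges.

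The vertices $z_{i(f)}(A_f)$ lie outside $Y_0$, and we claim that they are distinct. Let $f\ne f'$. If $i(f)\ne i(f')$, then the two vertices are in different sets $Y_i$. If $i(f)=i(f')$, then this index is $1$ and one of the two edges, say $f$, has no endpoint of color $1$. So the vertex of $A_f$ in $W_1$ is private to $A_f$, and $z_1(A_f)\ne z_1(A_{f'})$ because $1\in J_1$. Therefore the hyperedges $A_f\cup\{z_{i(f)}(A_f)\}$ form a copy of $F^{(r)+}$. This contradiction finishes the proof.
\end{proof}

Finally, we deduce the Ramsey bounds. We use the standard estimate $R_q(K_k)\le q^{qk}$ and a standard averaging argument. If $n\ge R=R_q(K_k)$, then in any $q$-coloring of $K_n$ every set of $R$ vertices contains a monochromatic $K_k$. So the number of monochromatic copies of $K_k$ is at least
\begin{equation}\label{mult}
\binom nk\Big/\binom Rk\ge\Bigl(\frac nR\Bigr)^k.
\end{equation}
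We also need Theorem \ref{main} with $r=2\Delta$. Since $\binom{3\Delta}{\Delta}\le(27/4)^\Delta$ and $(2\Delta)!\ge\Delta^\Delta$, it gives
\begin{equation}\label{double}
\ex(n,K_{2\Delta},F)\le(27nm)^\Delta
\end{equation}
for every graph $F$ with at most $m$ vertices and maximum degree at most $\Delta$.

\begin{proof}[Proof of Theorem \ref{ramsey}]
For \textbf{(i)}, let $R=R_q(K_{2\Delta})$ and $n=28qR^2m$. Suppose that a $q$-coloring of $K_n$ has no monochromatic $F$. We apply (\ref{mult}) with $k=2\Delta$, and (\ref{double}) to each color. This gives
\[
\Bigl(\frac nR\Bigr)^{2\Delta}\le q(27nm)^\Delta.
\]
Hence $n\le 27q^{1/\Delta}R^2m$, a contradiction. The other two bounds follow from $R\le q^{2q\Delta}$.

For \textbf{(ii)}, we treat the vertices of high degree separately, as in \cite{aks}. Let $\Delta=\lceil\sqrt e\,\rceil$. At most $2e/\Delta\le 2\Delta$ vertices of $F$ have degree more than $\Delta$. Deleting them leaves a graph $F'$ with at most $2e$ vertices and maximum degree at most $\Delta$. If $F'$ has no vertices, then $F\subseteq K_{2\Delta}$ and we are done, so assume otherwise.

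Let $R=R_q(K_{4\Delta})$ and $n=55qeR^4$. Suppose that a $q$-coloring of $K_n$ has no monochromatic $F$, and consider the graph formed by one color. In this graph the common neighborhood of any $K_{2\Delta}$ is $F'$-free, as otherwise we could map the deleted vertices into the clique and obtain $F$. By (\ref{double}), this graph has at most $n^{2\Delta}(54ne)^\Delta$ copies of $K_{4\Delta}$. Now (\ref{mult}) with $k=4\Delta$ gives
\[
\Bigl(\frac nR\Bigr)^{4\Delta}\le q\,n^{2\Delta}(54ne)^\Delta.
\]
Hence $n\le 54q^{1/\Delta}eR^4$, a contradiction. We conclude that $R_q(F)\le 55e\,q^{16q\Delta+1}=q^{O(q\sqrt e)}$.
\end{proof}

\section{Concluding remarks}

For graphs of maximum degree $\Delta$, Theorem \ref{expa} leaves one uniformity above $\Delta$ where only the order of magnitude is obtained, namely $r=\Delta+1$. There the cliques counted by Theorem \ref{main} may contribute as much as the construction in (\ref{cross}). We do not know whether (\ref{cross}) is always asymptotically sharp in this case.

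It would be very interesting to replace maximum degree by degeneracy. Is there an absolute constant $C$ such that $\ex(n,K_r,F)=O(n^{Cd})$ for every $d$-degenerate graph $F$ and every $r$? Our procedure does not give this. In a degenerate graph a vertex may be forced to wait for a neighbor, which waits for another one, and so on, and a long chain of this kind uses up all the levels. A positive answer with constants as good as those in Theorem \ref{main} would extend Theorem \ref{ramsey}~\textbf{(i)} to degenerate graphs, with polynomial dependence on the number of vertices.

We made no attempt to optimize the exponent $8\Delta$ in Theorem \ref{ramsey}. The coloring enters the proof only through (\ref{mult}), so any better lower bound on the number of monochromatic cliques improves the exponent at once.

\end{document}
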